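\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}
\newcommand{\bff}{\mathbf f}\newcommand{\bfg}{\mathbf g}\newcommand{\bT}{\mathbf T}
\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\vol}{vol}
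\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Col}{Col}

\title{The Iwasawa main conjecture for Rankin--Selberg convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the three-variable Iwasawa main conjecture for the convolution of two Hida families, under explicit hypotheses on their levels and residual representations. The equality is integral, holds on every component of weight space, and needs no complex multiplication. It implies the $p$-part of the Bloch--Kato formula for the critical values of $L(f\otimes g,s)$. A special case is the rank zero Birch--Swinnerton-Dyer formula, with its converse, for icosahedral twists of elliptic curves.

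The lower bound on the Selmer group comes from the integrality of Gan--Gross--Prasad periods of endoscopic forms on the definite group $U(3)\times U(4)$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

Let $f$ and $g$ be newforms of weights $k>l$, ordinary at a prime $p$. Hida \cite{Hida} showed that the critical values of $L(f\otimes g,s)$ are interpolated by a $p$-adic function of $s$ and of the two weights. Beilinson--Flach classes give this function an arithmetic meaning. They account for its factorisation at $f=g$, proved by Dasgupta \cite{Das} and extended to supersingular forms by Arlandini and Loeffler \cite{AL}. The central problem about it is the Iwasawa main conjecture, which predicts that it generates the Fitting ideal of a Selmer group.

Kings, Loeffler and Zerbes \cite{KLZ} proved one divisibility in the cyclotomic variable, and B\"uy\"ukboduk and Ochiai \cite{BO} extended it to three variables. They need a big image hypothesis which fails, for instance, for two elliptic curves. The opposite divisibility has been obtained when one form has complex multiplication \cite{SU,Wan,CW}. In this paper we prove both divisibilities without complex multiplication.

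Let $p\ge7$. Let $\bff,\bfg$ be primitive Hida families of tame levels $N_\bff,N_\bfg$, with coefficients in normal domains $\mathbb I,\mathbb J$, and put $N=N_\bff N_\bfg$. Let $T_\bff,T_\bfg$ be their rank two Galois lattices, normalised so that at $p$ there is a line $T^+$ with unramified quotient. Let $\alpha_\bff,\alpha_\bfg$ be the residual $U_p$-eigenvalues, $\chi_\bfg$ the prime-to-$p$ character of $\bfg$, and $m$ the order of $\chi_\bfg(p)$. We assume:
\begin{enumerate}
\item[(H1)] $(N_\bff,N_\bfg)=1$, $p\nmid N\varphi(N_\bff)$, and the prime-to-$p$ character of $\bff$ is trivial.
\item[(H2)] The restriction of $\bar T_\bff\otimes\bar T_\bfg$ to $G_{\Q^{\rm ab}}$ is absolutely irreducible, and its image contains $-1$.
\item[(H3)] The families are minimally ramified: at each $q\mid N$, a subgroup of $I_q$ of finite index prime to $p$ acts unipotently on each lattice, and if this action is non-trivial then it is residually non-trivial.
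\item[(H4)] The four elements $\alpha_\bff^{\pm m},\alpha_\bfg^{\pm m}$ are distinct.
\end{enumerate}
Put $\cR=\mathbb I\,\hat\otimes\,\mathbb J\,\hat\otimes\,\Z_p[[\Z_p^\times]]$, and let $\mathbf j$ be the universal character of $\Z_p^\times$. Set
\[
\bT=T_\bff\otimes T_\bfg(-\mathbf j),\qquad \bT^+=T_\bff^+\otimes T_\bfg(-\mathbf j),\qquad
\bT^\flat=\bT^++T_\bff\otimes T_\bfg^+(-\mathbf j).
\]
Let $\cL\in\cR$ be Hida's $p$-adic $L$-function, normalised with the canonical period of $\bff$. Let $\tH^i$ denote the cohomology of the Selmer complex with the indicated condition at $p$. Both are recalled in \S\ref{sec:prelim}.

\begin{thmintro}[The main conjecture]\label{thm:A}
Under \textup{(H1)--(H4)}, we have $\Fitt_\cR\tH^2(\bT,\bT^+)=(\cL)$.
\end{thmintro}

The module $\tH^2(\bT,\bT^+)$ has a square presentation which commutes with base change, so the theorem can be specialised at any point $x$. Let $T_x$ be the specialisation of $\bT$, and put $V_x=T_x^*(1)\otimes\Q$.

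\begin{thmintro}[Special values]\label{thm:B}
Assume \textup{(H1)--(H4)}.
\begin{enumerate}
\item[(i)] Let $x$ correspond to classical forms $f,g$ of weights $k>l\ge1$ and to a critical value $L(V_x,0)=L(f\otimes g\otimes\chi,s)$, where $l\le s<k$ and $\chi$ has $p$-power conductor. The Selmer group $\Sel(T_x)$ is finite if and only if this value is non-zero. Its Fitting ideal is generated by the algebraic part \eqref{eq:interp} of the value.
\item[(ii)] Let $x$ be any point with values in a $p$-adic field. The Beilinson--Flach class $z_x\in\tH^1(T_x,T_x^\flat)$ is non-zero if and only if $\tH^2(T_x,T_x^\flat)$ is finite. In that case its index is the order of this group.
\end{enumerate}
\end{thmintro}

\begin{thmintro}[Elliptic curves]\label{thm:C}
Let $A/\Q$ be an elliptic curve without complex multiplication.
\begin{enumerate}
\item[(i)] Let $A'$ be another such curve, of conductor prime to that of $A$ and not geometrically isogenous to $A$. The main conjecture for $T_pA\otimes T_pA'$ holds for a set of primes $p$ of density one.
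\item[(ii)] Let $\rho$ be an odd two-dimensional Artin representation with projective image $A_4$, $S_4$ or $A_5$, of conductor prime to that of $A$. Let $p$ be a sufficiently large ordinary prime, $\beta$ an eigenvalue of $\rho(\Fr_p)$, and $m$ the order of $\det\rho(\Fr_p)$. Suppose that $a_p(A)^{\pm m},\beta^{\pm m}$ are distinct modulo the chosen prime above $p$. Then $\Sel(T_pA\otimes\rho)$ is finite if and only if $L(A,\rho,1)\ne0$, and its Fitting ideal is generated by $L(A,\rho,1)/\Omega_A^+\Omega_A^-$.
\end{enumerate}
\end{thmintro}

We do not treat non-ordinary forms, and (H2) excludes the case where $\bfg$ is a twist of $\bff$.

\subsection{Strategy of the proof}

The Euler system shows that $\cL$ is a multiple $h\cL^{\rm alg}$ of its algebraic counterpart. Since $\cR$ is semilocal, it suffices to show that $h$ is a unit at one point of each local factor. We take $f$ of weight $4$, $g$ of weight $2$ and $s=3$. Over a suitable abelian CM field $E$, the sum $f\boxplus g$ is then the parameter of an endoscopic form of trivial weight on a definite group $U(4)$. Our $L$-value is a factor of its adjoint $L$-value.

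We pair this form with a form on $U(3)$ whose parameter is a sum of three characters. The period is a finite sum of integers. By the Ichino--Ikeda formula, its square is a central $L$-value divided by the adjoint $L$-values, times the Petersson norms. The norms are bounded by adjoint Selmer groups. So the Selmer group is large, provided that the central value is nearly a unit and the characters contribute almost nothing. We arrange this in \S\ref{sec:toric}. In \S\ref{sec:periods} we compare the period of $f$ with that of its base change. The resulting inequality concerns the product of all twists by characters of $E/\Q$, and the Euler system bound for each twist forces equality for each.

Endoscopic congruences were first applied to this Selmer group through Yoshida lifts \cite{BDSP,AK}. Hsieh and Palvannan \cite{HP} bound the Selmer group below by the congruence ideal of a family of such lifts, on a self-dual two-variable slice. Hsieh and Liu have announced work relating that ideal to the $p$-adic $L$-function. Our argument uses no theta lift, and the base change reaches twists which are not self-dual.

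Several other ideas are borrowed. Playing a lower bound over a larger field against an Euler system is the method of \cite{BCS}. Lemma \ref{lem:generic} is a form of the commutator argument introduced in 2026 by OpenAI and by Fan and Wan, and axiomatised by Xu; see \cite[\S\S1.5, 1.7]{Xu}. Proposition \ref{prop:vatsal} follows Vatsal \cite{Vat}. The use of Zariski density in Proposition \ref{prop:cm} goes back to Hida.

\section{Selmer groups and $p$-adic $L$-functions}\label{sec:prelim}

\subsection{Notation and preliminaries}

Fix an isomorphism $\overline\Q_p\cong\C$, and use it to define $\ord$ on $\C$, with $\ord p=1$. We call $a\in\C$ \emph{integral} if $\ord a\ge0$ and a \emph{unit} if $\ord a=0$. We write $a\sim b$ if $\ord a=\ord b$.

Coefficients lie in a $p$-adic integer ring $\cO$, with residue field $\F$, which we enlarge freely. For a cofinitely generated $\cO$-module $X$, let $\ord X$ be the valuation of the Fitting ideal of its dual. The Teichm\"uller character is $\omega$, and $\Q_p(1)$ has Hodge--Tate weight $1$. Our $L$-functions have no archimedean factors, and a superscript $S$ removes the Euler factors at $S$. We put $n(y)=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$.

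\subsection{Selmer complexes}\label{sec:selmer}

Let $k$ be a number field and $A$ a complete noetherian local ring with residue field $\F$. Let $T$ be a free $A$-module with an action of $G_k$, with stable direct summands $T^+_w$ for $w\mid p$. Call $w\nmid p$ \emph{inactive} if $H^*(k_w,\bar T)=0$. Suppose that:
\begin{itemize}
\item $H^0(k,\bar T)=H^0(k,\bar T^*(1))=0$;
\item $H^0(k_w,\bar T/\bar T_w^+)=H^2(k_w,\bar T_w^+)=0$ for $w\mid p$;
\item each $w\nmid p$ is inactive, or else $T^{I_w}$ is a direct summand lifting $\bar T^{I_w}$.
\end{itemize}
Form the Selmer complex \cite{Nek} with the conditions $T_w^+$ above $p$ and the unramified condition at the other active places. It commutes with base change. It is represented by $M\colon A^a\to A^b$ in degrees $1,2$, with $M\equiv0$ modulo the maximal ideal. We have $\tH^1\subset H^1(k,T)$, and $\tH^2(\bar T)$ is dual to $\tH^1(\bar T^*(1))$.

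For $A=\cO$, let $\Sel(T)\subset H^1(k,T\otimes\Q_p/\Z_p)$ be defined by the same local conditions. If $a=b$, then $\ord\Sel(T)=\ord\det M$.

By (H4), the four characters of $\bar\bT|_{G_{\Q_p}}$ are non-trivial over $\Q_{p^m}(\mu_p)$. With (H1)--(H3), this shows that the above applies to each local factor of $\cR$. The Euler characteristic formula gives $a=b$ for $\bT^+$, and $a=b+1$ for $\bT^\flat$. Let $\cL^{\rm alg}$ be the determinant in the first case. It generates $\Fitt\tH^2(\bT,\bT^+)$.

\subsection{The $p$-adic Rankin--Selberg $L$-function}

Let $\Omega_f$ be Hida's canonical period of a specialisation $f$ of $\bff$. It is the Petersson norm, modified at $p$, divided by the congruence number. We have $\Omega_f\sim\Omega_f^+\Omega_f^-$, where $\Omega_f^\pm$ make the modular symbols of $f$ integral and primitive; see \cite[\S1.4]{Hsieh}.

By \cite{Hida} and \cite[Theorem A]{CH}, there is $\cL\in\cR$ such that, for $x$ as in Theorem \ref{thm:B}(i),
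\begin{equation}\label{eq:interp}
\cL(x)\sim\frac{\Gamma_\C(s)\,\Gamma_\C(s+1-l)\,L(V_x,0)}{\varepsilon_p(V_x^+)\,\Omega_f}.
\end{equation}
Here $V_x^+$ is the annihilator of $T_x^+$, and $\varepsilon_p$ is the local constant of its Weil--Deligne representation. We have omitted the modified Euler factors at $p$, which are units by (H4). Since the levels are coprime, the primitive and imprimitive $L$-functions agree.

\section{The Beilinson--Flach Euler system}

\subsection{Generic twists}

Let $\xi\colon G_k\to\Z/p^n$ be ramified only at inactive places. Twisting $T$ by $(1+X)^\xi$ lifts $M$ to a matrix over $A[\Z/p^n]$. Modulo the maximal ideal of $A$, the coefficient of $X$ in this matrix is, up to sign, the cup product
\[
\beta_\xi\colon\tH^1(\bar T)\to\tH^2(\bar T),\qquad x\mapsto\xi\cup x .
\]

\begin{lemma}\label{lem:generic}
Let $\bar T_1,\dots,\bar T_e$ be absolutely irreducible and as in \S\ref{sec:selmer}, with the $2e$ modules $\bar T_i,\bar T_i^*(1)$ pairwise non-isomorphic. Suppose that $\sigma\in G_{k(\mu_{p^\infty})}$ acts on each $\bar T_i$ as a scalar different from $1$. Put $k_n=k(\bar T_1,\dots,\bar T_e,\mu_{p^n})$.

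Consider the characters $\xi\colon G_k\to\Z/p^n$ ramified at a single prime, which has degree one, lies outside a given finite set, and has Frobenius $\sigma$ in $k_n$. The maps $\beta_\xi$ span $\bigoplus_i\Hom(\tH^1(\bar T_i),\tH^2(\bar T_i))$.
\end{lemma}

\begin{proof}
Choose a finite set $S$ containing the given set, the places above $p$, the ramified places, and generators of the class group. Replace $\sigma$ by its prime-to-$p$ part, so that it is trivial on $k(\mu_{p^n},\sqrt[p^n]{\cO_{k,S}^\times})$. If $w\notin S$ splits in this field, class field theory gives a character $\xi$ which is totally ramified at $w$, unramified elsewhere, and locally trivial at $S$.

A non-zero linear form on the direct sum is given by a tensor $\sum x_a\otimes y_a$, with $x_a\in\tH^1(\bar T_{i(a)})$ and $y_a\in\tH^1(\bar T^*_{i(a)}(1))$. We may take the $x_a$ linearly independent, and likewise the $y_a$. The cocycle $\sum x_a\cup y_a$, with values in $\F(1)$, is locally trivial. So it equals $db$ for a cochain $b$ on $G_{k,S}$.

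The pairing $\sum\langle\beta_\xi x_a,y_a\rangle$ is the sum of the local invariants of $\xi\cup(b-b_u)$, where $b_u$ is the primitive supplied by the local conditions at $u$. Only $u=w$ contributes. There $x_a$ is the coboundary of $(\Fr_w-1)^{-1}x_a(\Fr_w)$. Hence the pairing is a non-zero multiple of
\[
\mathfrak h(\Fr_w)=b(\Fr_w)-\bigl(\text{a function of the values }x_a(\Fr_w),\,y_a(\Fr_w)\bigr).
\]

Take $g,g'\in G_{k_n}$. Replacing $\sigma$ by $\sigma[g,g']$ changes neither its action on the Kummer field nor the values of $x_a,y_a$. It changes $b$ by
\[
\pm\sum_a\bigl(\langle x_a(g),y_a(g')\rangle-\langle x_a(g'),y_a(g)\rangle\bigr).
\]
The element $\sigma$ is central in $\mathrm{Gal}(k_n/k)$ and has no fixed vectors, so restriction to $k_n$ is injective on our $H^1$'s. The hypotheses now imply that the vectors $(x_a(g),y_a(g))_a$ span $\bigoplus_a\bar T_{i(a)}\oplus\bar T_{i(a)}^*(1)$. The displayed alternating form is therefore non-zero for some $g,g'$. One of $\mathfrak h(\sigma)$ and $\mathfrak h(\sigma[g,g'])$ is then non-zero, and Chebotarev's theorem supplies $w$.
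\end{proof}

\subsection{The upper bound}

We use the following results of \cite[\S\S5, 8, 10]{KLZ}. For $c>1$ prime to $6pN$, and $t$ squarefree and prime to $6pNc$, there are classes ${}_cz_t\in H^1(\Z[\mu_t,1/tNp],\bT)$ with these properties.
\begin{enumerate}
\item[(a)] At $p$ they come from $\bT^\flat$.
\item[(b)] The corestriction of ${}_cz_{tq}$ is a multiple of ${}_cz_t$. Modulo $q-1$, the multiplier is a unit times the Euler factor at $q$.
\item[(c)] Put $u_c=c^2-c^{2\mathbf j-\mathbf k-\mathbf k'}\chi_\bfg(c)^{-1}\sigma_c^2$, where $\mathbf k+2,\mathbf k'+2$ are the weights. Then $u_{c'}\cdot{}_cz_t=u_c\cdot{}_{c'}z_t$.
\item[(d)] There is an $\cR$-linear map $\Col\colon H^1(\Q_p,\bT^\flat/\bT^+)\to\cR$ such that $\Col({}_cz_1)$ is a unit times $u_c\cL$.
\end{enumerate}
The element $u_c\in\cR$ is not a zero-divisor. The classes are unramified at $N$, being norm-compatible in the cyclotomic tower.

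Work in a local factor of $\cR$, again denoted $\cR$. Let $M\colon\cR^{r+1}\to\cR^r$ represent the Selmer complex for $\bT^\flat$, and let $\mathbf m\in\ker M$ be its vector of signed maximal minors.

\begin{proposition}\label{prop:upper}
We have ${}_cz_1=u_ch_0\mathbf m$ and $\cL=h\cL^{\rm alg}$, for some $h_0,h\in\cR$ with $h_0\mid h$.
\end{proposition}

\begin{proof}
The module $\bar\bT^*(1)$ is the twist of $\bar\bT$ by an odd character, so by (H2) it is not isomorphic to $\bar\bT$. Thus Lemma \ref{lem:generic} applies, with $\sigma$ acting as $-1$. For each $n$, choose $r(r+1)$ characters whose maps $\beta_\xi$ form a basis, and one more character $\xi_0$ of the same kind. Take their conductors to be distinct.

Twisting gives a matrix $M_n$ lifting $M$, over the group ring of $(\Z/p^n)^{r(r+1)+1}$. This ring is a quotient of $\cR[[X]]=\cR[[X_0,\dots,X_{r(r+1)}]]$. By (a) and (b), the Euler system gives a vector in $\ker M_n$ whose augmentation is a unit times ${}_cz_1$. Choose also $c'\equiv1\pmod{6Np^n}$ with $\sigma_{c'}=1+X_0$, and take the vector attached to $c'$.

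By compactness, these data converge along a subsequence to a matrix $M_\infty$ over $\cR[[X]]$ and vectors $z,z'\in\ker M_\infty$. By (c),
\[
\bigl(1-(1+X_0)^2\bigr)z=u_\infty z',
\]
where $u_\infty$ has constant term $u_c$.

The entries of $M_\infty$, together with $X_0$, are coordinates on $\cR[[X]]$. So $M_\infty$ is a generic matrix, and its kernel is free on its vector of minors $\mathbf m_\infty$. Write $z=y\,\mathbf m_\infty$ and $z'=y'\mathbf m_\infty$. Since $u_\infty$ is not a zero-divisor modulo $X_0$, the relation gives $X_0\mid y'$, and hence $u_\infty\mid y$. Setting $X=0$ proves the first claim.

By (H4), $R\Gamma(\Q_p,\bT^\flat/\bT^+)\simeq\cR[-1]$. So the Selmer complex for $\bT^+$ is obtained by adjoining to $M$ the row $\lambda$ given by localisation at $p$. Thus $\cL^{\rm alg}$ is a unit times $\lambda(\mathbf m)$. As $\Col$ is a multiple of $\lambda$ on $\ker M$, the second claim follows from (d).
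\end{proof}

The Beilinson--Flach class in Theorem \ref{thm:B} is the specialisation of $h_0\mathbf m=u_c^{-1}\cdot{}_cz_1$.

\section{Base change}

\subsection{Choice of fields}\label{sec:fields}

Choose a point $x$ of our local factor at which $f$ has weight $4$, $g$ has weight $2$, $s=3$, and all finite characters have order prime to $p$. Absorb the power of $\omega$ into $g$, so that $T_x=T_f\otimes T_g(-2)$.

Let $\eta,\eta',\eta''$ be odd quadratic characters of distinct prime conductors not dividing $6Np$, equal to $1$ at all primes dividing $Np$. Let $K$ be the field of $\eta$. Let $F$ be the totally real field whose character group is generated by
\[
\omega\eta',\qquad\eta\eta'',\qquad\chi_\bfg\eta'^{\,a},\qquad\theta .
\]
Here $a$ is chosen to make the third character even. The character $\theta$ is even, of $2$-power order and of a new prime conductor. It has $\theta(p)=1$, and $\theta(q)$ has sufficiently large order for every $q\mid N$.

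Put $E=KF$ and $d=[F:\Q]$, and let $D$ be the discriminant of $F$. We also write $\eta$ for the character of $E/F$. The following properties are read off from the generators.
\begin{itemize}
\item $d$ is even and prime to $p$, and $\mu_p\not\subset E$.
\item $E/F$ is unramified at all finite places, and the places above $Np$ split.
\item $F_v=\Q_{p^m}(\mu_p)$ for $v\mid p$.
\item The base changes $f_1,f_2$ of $f,g$ to $F$ have trivial central character and are unramified outside $N$. At $p$ this uses (H4) to exclude the Steinberg case.
\end{itemize}
Let $\rho_1,\rho_2$ be the Galois representations of $f_1,f_2$, and let $k_1=4$, $k_2=2$ be their weights. By (H2), the $\bar\rho_i$ remain irreducible and distinct over $E(\mu_p)$. The choice of $\theta$ ensures that if $\rho_i$ is irreducible at $v\mid N$, then it is irreducible on inertia.

\subsection{Normalised $L$-values}

Let $\cT=\mathrm{Res}_{E/F}\mathbb G_m/\mathbb G_m$. An \emph{anticyclotomic character} is an automorphic character of $\cT$. It has \emph{type $n$} if its infinity type is $\prod(z/\bar z)^{n}$ or its inverse, the product being over the CM type induced from $K$. We identify it with its $p$-adic avatar. All our anticyclotomic characters are unramified at $p$.

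Put $M_0=\Ind_E^FT_x$, and let $\ad$ denote the trace zero adjoint. For each value $L$ in the table below, set
\[
L^*=L\cdot\prod_a D^{a-1/2}\pi^{-ad},
\]
where $a$ runs over the listed integers. These are the positive Hodge--Tate weights of the corresponding motive over $F$.
\[
\begin{array}{l|l|l}
\text{notation}&L&a\\\hline
L^*(M_0)&L(1,f_{1,E}\times f_{2,E})&2,2,3,3\\
L^*(\ad\rho_i)&L(1,\ad f_i)&1,k_i\\
L^*(\eta)&L(1,\eta)&1\\
L^*(\nu)&L(1,\nu),\ \nu\text{ of type }n\in\{1,2\}&n+1\\
L^*(f_i,\psi)&L(\frac12,f_{i,E}\otimes\psi),\ \psi\text{ of type }0&k_i/2,\,k_i/2\\
L^*(f_i,\psi)&L(\frac12,f_{i,E}\otimes\psi),\ \psi\text{ of type }1&1,\,k_i/2+1\\
L^*(f_1\otimes\kappa)&L(\frac32,f_1\otimes\kappa),\ \kappa\text{ of finite order}&3
\end{array}
\]
The table uses the automorphic normalisation, so the last value is at $s=3$ classically.

Let $M$ be one of $M_0$, $\ad\rho_i$, $\eta$, $\Ind\nu$. Define $\Sel(M)$ by the unramified condition away from $p$. At $p$, take the classes which come from the part of non-negative weight and are unramified in weight zero. Let $\Sel^S(M)$ have no condition at a finite set $S$ of places prime to $p$. Put
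\[
\delta(M)=\ord L^*(M)-\ord\Sel(M),\qquad\delta^S(M)=\ord L^{*S}(M)-\ord\Sel^S(M).
\]

For $v\nmid p$ and $W=M\otimes\Q_p/\Z_p$, we have $H^1(F_v,W)/H^1_{\rm ur}=W_{I_v}(-1)^{\Fr_v}$. Since $W_{I_v}$ is divisible, this group has the same valuation as $L_v(1,M)^{-1}$. Hence
\begin{equation}\label{eq:imprim}
\delta^S(M)\ge\delta(M).
\end{equation}
The class number formula gives $\delta(\eta)=0$.

\subsection{Reduction to an inequality}

\begin{proposition}\label{prop:reduction}
If $\delta(M_0)\le2d\ord\Omega_f$, then the element $h$ of Proposition \ref{prop:upper} is a unit.
\end{proposition}

\begin{proof}
Let $\chi$ run over the $2d$ characters of $E/\Q$. Write each as a power of $\omega$ times a character $\chi_0$ of conductor prime to $p$. The pair $(\bff,\bfg\otimes\chi_0)$ satisfies (H1)--(H4). Proposition \ref{prop:upper} therefore gives $\cL_\chi(x)=h_\chi(x)\cL_\chi^{\rm alg}(x)$, with $h_\chi(x)$ integral. The values $\cL_\chi(x)$ are non-zero, since they lie on the edge of the critical strip.

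Local constants are inductive up to fourth roots of unity. Over $F_v$, each character of $V_x^+$ is a power $a$ of the cyclotomic character times an unramified one. So it contributes $D^{1/2-a}$ to the product of the local constants at $v\mid p$, up to a unit. Thus \eqref{eq:interp} gives
\[
\prod_\chi\cL_\chi(x)\sim L^*(M_0)/\Omega_f^{2d}.
\]
As $p\nmid[E:\Q]$, we also have $\Sel(M_0)=\bigoplus_\chi\Sel(T_x\otimes\chi)$. Therefore
\[
\sum_\chi\ord h_\chi(x)=\delta(M_0)-2d\ord\Omega_f\le0 .
\]
Every term vanishes, and $h$ is a unit because $\cR$ is local.
\end{proof}

\section{Endoscopic congruences}\label{sec:endo}

Let $S$ be a non-empty finite set of places of $F$, prime to $p$ and split in $E$, containing those above $N$. Let $\psi_1,\psi_2$ be anticyclotomic characters of types $1$ and $0$, unramified outside $S$. Put
\[
\nu_1=\psi_1^2,\qquad\nu_2=\psi_1\psi_2,\qquad\nu_3=\psi_1\psi_2^{-1},\qquad
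\Lambda^S=\prod_{i=1,2}L^{*S}(f_i,\psi_1)^2L^{*S}(f_i,\psi_2).
\]
Throughout this section we assume that $\Lambda^S\ne0$, and that each $\bar\nu_j$ is non-trivial on every decomposition group above $p$.

\subsection{Forms on definite unitary groups}

Let $U_3\subset U_4$ be the unitary groups of the standard positive definite Hermitian forms over $E/F$. Consider the parameters
\[
\Pi_4=f_{1,E}\boxplus f_{2,E},\qquad\Pi_3=\psi_1\boxplus\psi_2\boxplus\psi_1^{-1}.
\]
They are Hermitian Arthur parameters in the sense of \cite{BPCZ}. They are tempered, and at infinity they are the parameters of the trivial representations.

We have $L(\frac12,\Pi_3\times\Pi_4)\ne0$. By \cite[Theorem 1.1.5.1]{BPCZ}, some automorphic representation with these parameters, on some pair of unitary groups, has a non-zero diagonal period. Each local packet has just one distinguished member \cite{BP}. This is the trivial representation of the definite pair at infinity, and the spherical representation at the inert places. So we obtain a representation of $U_3\times U_4$, trivial at infinity and spherical outside $S$. It has multiplicity one \cite{KMSW}.

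Let $v\in S$, with uniformiser $\varpi_v$ and an additive character $\mathbf e$ of conductor $\cO_v$. For large $b$, let $J_n\subset\GL_n(F_v)$ be the group of matrices $1+(y_{ij})$ with $y_{ij}\in\varpi_v^{b-2b(j-i)}\cO_v$. It has the character $\vartheta=\mathbf e(\sum y_{i,i+1})$, and $J_4\cap\GL_3=J_3$. These groups have pro-order prime to $p$.

Let $W$ be a Whittaker function of type $(J_n,\vartheta)$. Applying the last column of $J_n$, and inducting, shows that its restriction to $\GL_{n-1}$ is supported on $N_{n-1}J_{n-1}$, where $N_{n-1}$ is the unipotent subgroup. Restriction to $\GL_{n-1}$ is injective. So these \emph{Howe vectors} form a line in any generic irreducible representation, once $b$ is large.

Let $K_n\subset U_n(\A_F)$ be the compact group which is $J_n$ at $S$ and maximal elsewhere. Take primitive $\cO$-valued eigenforms $\phi_4,\phi_3$ on the two groups, of types $\vartheta,\vartheta^{-1}$ respectively. Take primitive forms $\phi_4^\vee,\phi_3^\vee$ of the opposite types in the contragredients.

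Define $\langle\phi_n,\phi_n^\vee\rangle$ by summing over $U_n(F)\backslash U_n(\A_F)/K_n$, dividing by the orders of the stabilisers. These orders are prime to $p$, so the pairing is perfect on integral forms. Define $P$ and $P^\vee$ by summing $\phi_3\phi_4$ and $\phi_3^\vee\phi_4^\vee$ over the double cosets for $U_3$ in the same way. Both are integral.

The Galois representations of $\Pi_4,\Pi_3$ extend to $r_4,r_3$, with values in the groups $\mathcal G_n$ of \cite{CHT}. Their full adjoint representations are
\begin{equation}\label{eq:adjoint}
\mathfrak g_4=M_0\oplus\ad\rho_1\oplus\ad\rho_2\oplus\eta^{\oplus2},\qquad
\mathfrak g_3=\eta^{\oplus3}\oplus\bigoplus_j\Ind\nu_j .
\end{equation}
We extend $L^*$ and $\Sel$ to direct sums in the obvious way.

\begin{proposition}\label{prop:II}
We have
\[
\frac{PP^\vee}{\langle\phi_3,\phi_3^\vee\rangle\langle\phi_4,\phi_4^\vee\rangle}\sim\frac{\Lambda^S}{L^{*S}(\mathfrak g_3)L^{*S}(\mathfrak g_4)}.
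\]
\end{proposition}

\begin{proof}
Put $\Delta=\prod_{i=1}^4L(i,\eta^i)$, and use Tamagawa measures. The Ichino--Ikeda formula \cite[Theorem 1.1.6.1]{BPCZ} says that the product of the two period integrals, divided by the Petersson products, equals
\begin{equation}\label{eq:II}
2^{-*}\,\frac{\Delta^S\,L^S(\frac12,\Pi_3\times\Pi_4)}{L^S(1,\mathfrak g_3)L^S(1,\mathfrak g_4)}\,\vol(K_3^{S\cup\infty})\prod_{v\in S\cup\infty}I_v .
\end{equation}
Here $I_v$ is the integral over $U_3(F_v)$ of the normalised matrix coefficient. At infinity it is the volume of $U_3(F_v)$.

At $v\in S$, use the measures given by invariant differential forms. Then $I_v$ is a product of two Rankin--Selberg integrals, divided by two Kirillov inner products \cite[Proposition 4.10]{Zhang}. By the support property of Howe vectors, each of these is a power of $q_v$ when $W(1)=1$. So is $\vol J_n$.

Passing from integrals to finite sums multiplies \eqref{eq:II} by $\vol K_4/\vol K_3$. The factors $\vol K_3$ cancel, and
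\[
\vol K_4\sim D^{-8}\pi^{10d}/\Delta^S .
\]
It remains to compare with the table. The sums $\sum(a-\frac12)$ are $14$ for $\Lambda^S$, and $7+15$ for $\mathfrak g_3\oplus\mathfrak g_4$. The sums $\sum a$ are $20$ and $10+20$. So the normalising factors have ratio $D^{-8}\pi^{10d}$, as required.
\end{proof}

\subsection{The congruence bound}

\begin{proposition}\label{prop:cong}
For $n=3,4$ we have $\ord\langle\phi_n,\phi_n^\vee\rangle\le\ord\Sel^S(\mathfrak g_n)$.
\end{proposition}

\begin{proof}
The representation $\bar r_n|_{G_E}$ is a sum of $e$ distinct irreducible conjugate self-dual representations. So $\bar r_n$ is Schur in the sense of \cite{Thorne}. At each place above $p$, its $n$ diagonal characters are distinct, by (H4) or by the assumption on the $\bar\nu_j$.

Let $R$ classify deformations which are unramified outside $S$ and $p$, and which satisfy the following condition above $p$: the residual flag lifts, and inertia acts on the graded pieces as it does for $r_n$. The lifted flag is unique, since the characters are distinct. Let $\lambda\colon R\to\cO$ be the point $r_n$, with kernel $\fp$. Then $\fp/\fp^2$ is dual to $\Sel^S(\mathfrak g_n)$.

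We have $\Fitt_R(\fp)\subset\mathrm{Ann}(\fp)$, and $\lambda(\Fitt_R\fp)=\Fitt_\cO(\fp/\fp^2)$. So there is $t\in R$ with
\[
t\fp=0,\qquad\ord\lambda(t)=\ord\Sel^S(\mathfrak g_n).
\]
The block scalars $\mu_2^e$ act on $R$ and fix $\lambda$. After averaging, we may take $t$ invariant. By \cite[Proposition 3.2]{ANT}, the invariant subring is topologically generated by the coefficients of the characteristic polynomials of Frobenius elements.

Localise the module of integral forms at the maximal ideal of $\phi_n$ in the Hecke algebra of the split places outside $S$, including those above $p$. The spherical operators above $p$ have unit eigenvalues, congruent to the successive products of the unramified parts of the diagonal characters. So every eigenform in the localisation is ordinary, with the same ordered residual characters \cite{Ger}. Its Galois representation therefore defines a point of $R$.

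It follows that $t$ acts as an integral Hecke operator. It acts by $\lambda(t)$ on the line of $\phi_n$, and kills all other eigenspaces. Choose an integral form $\phi$ with $\langle\phi,\phi_n^\vee\rangle=1$. Then $t\phi=c\phi_n$ with $c\in\cO$, and $c\langle\phi_n,\phi_n^\vee\rangle=\lambda(t)$.
\end{proof}

Since $PP^\vee$ is integral, the last two propositions give $\delta^S(\mathfrak g_3)+\delta^S(\mathfrak g_4)\le\ord\Lambda^S$. Using \eqref{eq:adjoint}, \eqref{eq:imprim} and $\delta(\eta)=0$, we obtain the key inequality.

\begin{theorem}\label{thm:key}
$\displaystyle\delta(M_0)+\delta(\ad\rho_1)+\delta(\ad\rho_2)+\sum_j\delta^S(\nu_j)\le\ord\Lambda^S$.\qed
\end{theorem}

\section{Toric periods}\label{sec:toric}

We now choose $\psi_1$ and $\psi_2$. Since $\mu_p\not\subset E$, there is a prime $\ell\ge5$, split completely in $E$, with $\ell\nmid Np$ and $\ell\not\equiv1\pmod p$. Fix a place $\fl\mid\ell$ of $F$, and let $S_0$ be the set of places above $N\ell$. Write
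\[
\cT(F)\backslash\cT(\A_f)/\cT(\hat\cO_F^{\,\fl})=\Delta_\fl\times\Gamma,\qquad\Delta_\fl\text{ finite},\quad\Gamma\cong\Z_\ell,
\]
and let $\hat\Gamma$ be the group of finite order characters of $\Gamma$. Each split place has open decomposition group in $\Gamma$. Indeed, if a power of a prime $w\ne\bar w$ has generator $\alpha$, then $\alpha/\bar\alpha$ is not a root of unity.

\subsection{Test vectors}

Let $B$ be either $M_2(F)$ or the totally definite quaternion algebra over $F$ split at all finite places. Embed $E$ in $B$. Identify $B_v$ with $M_2(F_v)$ so that $\cO_{E,v}$ is integral, and diagonal when $v$ splits.

Let $S\supset S_0$ be as in \S\ref{sec:endo}. Let $\phi$ be an eigenform, spherical outside $S$, whose Kirillov functions at $S$ are $1$ at the identity and are characters on $\cO_v^\times$. For $\psi$ unramified outside $S$, let $\phi_\psi$ have Kirillov function $\psi_v^{-1}1_{\cO_v^\times}$ at each $v\in S$. It is an integral combination of translates of $\phi$ by elements $n(y)$. Put
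\[
P_S(\phi,\psi)=\sum_{t\in\cT(F)\backslash\cT(\A_f)/\cT(\hat\cO_F)}\psi(t)\phi_\psi(t).
\]
Adding an unramified place to $S$ multiplies $P_S$ by the inverse Euler factor of $L(\frac12,\phi\otimes\psi_v)$.

The \emph{depletion} at $v$ is $1$ minus the average of $n(y)$ over $y\in\varpi_v^{-1}\cO_v$. On newvectors it restricts the Kirillov function to $\cO_v^\times$. Further multiplication by a character of $\cO_v^\times$ is an invertible integral operation.

\begin{lemma}\label{lem:deplete}
Let $\bar\phi$ be a non-zero mod $p$ eigenform on the definite algebra, or a non-zero mod $p$ eigensymbol over $\Q$, with irreducible Galois representation. Suppose that its level at $v\nmid p$ is the conductor of that representation. Then its depletion at $v$ is non-zero.
\end{lemma}

\begin{proof}
Otherwise $\bar\phi$ is invariant under $n(\varpi_v^{-1}\cO_v)$. If the level is prime to $v$, then $\bar\phi$ is Eisenstein, by strong approximation or by Ihara's lemma. If not, a translate of $\bar\phi$ has smaller level at $v$, which is impossible.
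\end{proof}

\subsection{The definite case}

Let $B$ be definite. We realise $f_i$ in forms with values in the lattice $\bigotimes_{F\to\overline\Q_p}\mathrm{Sym}^{k_i-2}\cO^2$, with its standard perfect pairing. At $v\mid N$, take the newvector of a twist of minimal conductor, and twist back. This vector transforms by a character of a group $K_v=K_0(\varpi_v^c)$.

Let $\phi_i$ be the resulting primitive form, and $\phi_i^\vee$ the primitive form of the inverse type. Define $\langle\phi_i,\phi_i^\vee\rangle$ as a weighted sum, as before. In weight $4$, we form $P_S$ using the coordinate along $\otimes XY$ if $\psi$ has type $0$, and along $\otimes X^2$ or $\otimes Y^2$ if $\psi$ has type $1$.

\begin{proposition}\label{prop:definite}
Let $\psi$ have type $0$, or type $1$ if $i=1$. If $P_S(\phi_i,\psi)$ and $P_S(\phi_i^\vee,\psi^{-1})$ are units, then $\ord L^{*S}(f_i,\psi)=\delta(\ad\rho_i)$.
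\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:TW}
\ord\langle\phi_i,\phi_i^\vee\rangle=\ord\Sel(\ad\rho_i).
\end{equation}
Localise the module of forms at the maximal ideal of $\phi_i$, including the Hecke operators above $p$. By (H3) and \S\ref{sec:fields}, all forms in the localisation are ordinary at $p$ and minimally ramified elsewhere. The corresponding local lifting rings are formally smooth \cite[\S\S2.4.2, 2.4.4]{CHT}. At $p$ this holds because the ratio of the two residual characters is neither $1$ nor $\omega^{\pm1}$.

Also $p\ge7$, and $\bar\rho_i|_{F(\mu_p)}$ is absolutely irreducible. The Taylor--Wiles method, in the form given by Diamond and Kisin \cite{Dia,Kis}, therefore shows that the localised module is free over the deformation ring, and that this ring is a complete intersection. As usual, torsion is removed by an auxiliary place admitting no congruences. For a complete intersection, the congruence ideal is the Fitting ideal of the cotangent space. The pairing on the localised module is perfect, so \eqref{eq:TW} follows.

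Waldspurger's formula \cite{Wal} has the shape \eqref{eq:II}, with $\zeta_F(2)$ in place of $\Delta$, and with denominator $L(1,\ad f_i)L(1,\eta)$. Passing to finite sums as before gives
\begin{equation}\label{eq:wald}
\frac{P_S(\phi_i,\psi)P_S(\phi_i^\vee,\psi^{-1})}{\langle\phi_i,\phi_i^\vee\rangle}\sim
\frac{\pi^d}{D}\,\frac{L^S(\frac12,f_{i,E}\otimes\psi)}{L^S(1,\ad f_i)}\prod_{v\in S}\frac{\vol K_v}{(1-q_v^{-1})\sum_aW_v(\varpi_v^a)W_v^\vee(\varpi_v^a)} .
\end{equation}
Here $W_v,W_v^\vee$ are the Kirillov functions of $\phi_i,\phi_i^\vee$, and $\vol\mathrm{PGL}_2(\cO_v)=1-q_v^{-2}$.

If $c=0$, the sum in the denominator is $(1+q_v^{-1})L_v(1,\ad f_i)$. If $c>0$, then $\vol K_v\sim1-q_v^{-1}$ and the sum is $L_v(1,\ad f_i)$. Explicitly, it is $\zeta_v(2)$, $\zeta_v(1)$ or $1$ in the Steinberg, principal series and supercuspidal cases. So each local term is $L_v(1,\ad f_i)^{-1}$, up to a unit. By the table, the right side of \eqref{eq:wald} is $\sim L^{*S}(f_i,\psi)/L^*(\ad\rho_i)$. Now apply \eqref{eq:TW}.
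\end{proof}

\begin{proposition}\label{prop:vatsal}
Let $\psi_0$ have a type allowed above, and be unramified outside $\ell$. Then $P_{S_0}(\phi_i,\psi_0\xi)$ is a unit for all but finitely many $\xi\in\hat\Gamma$. The same holds for $\phi_i^\vee$.
\end{proposition}

\begin{proof}
We first check that the relevant coordinate of $\phi_1$ is non-zero modulo $p$. The element $\diag(\varpi_v,1)_{v\mid p}$ acts on the reduced lattice through the projection to an extreme weight line. If an extreme coordinate vanished identically, then $\prod_{v\mid p}T_v$ would kill $\bar\phi_1$. This contradicts ordinarity.

For the middle coordinate, let $y$ run over representatives of the product of the residue fields above $p$. Each residual embedding occurs exactly $p-1$ times in the tensor product. So $\sum_yn(y)(\otimes XY)\equiv\pm\otimes X^2$, all other power sums being zero. Hence the middle coordinate is non-zero too.

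Let $\bar\phi$ be the reduction of this coordinate, modified to have Kirillov function $1_{\cO_\fl^\times}$ at $\fl$, and $\psi_0^{-1}1_{\cO_v^\times}$ elsewhere in $S_0$. It is non-zero by Lemma \ref{lem:deplete} and (H3). Suppose that $\psi=\psi_0\xi$ has large conductor $\fl^n$, and put $u_n=n(\ell^{-n})$ at $\fl$. Up to a Gauss sum, which is a unit, the period reduces to $\sum_t\psi(t)\bar\phi(tu_n)$, summed over the ring class group of conductor $\fl^n$.

Suppose that this vanishes. Let $\F$ contain $\mu_\ell$ and the values of $\bar\phi,\bar\psi_0$, and write $\mu_{\ell^\infty}(\F)=\mu_{\ell^s}$. Multiply by $\xi(t)^{-1}$ and take the trace to $\F$. Only the coset of $\Delta_\fl\times(1+\ell^{n-s}\cO_\fl)$ through $t$ survives. We get
\begin{equation}\label{eq:trace}
\sum_{\tau\in\Delta_\fl}\psi_0(\tau)\bar\phi_\zeta(t\tau u_n)=0\quad\text{for all }t,\qquad
\bar\phi_\zeta=\sum_{y\bmod\ell^s}\zeta^y\,n(y/\ell^s)\bar\phi,
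\end{equation}
where $\zeta$ is a primitive $\ell^s$-th root of unity. The finitely many $\bar\phi_\zeta$ are permuted by $\cT(\cO_\fl)$, and their sum is $\ell^s\bar\phi$. So they are non-zero.

Since $E/F$ is unramified, $\cT(F_v)/\cT(\cO_v)$ is torsion-free for every $v$. It follows that the elements $\tau$ are distinct modulo $\cT(F)\cT(\A_f^\fl)$. Then \cite[Corollary 2.10]{CV} says the following for large $n$: the tuples $(t\tau u_n)_\tau$ fill out every product of fibres of the reduced norm that they meet.

Varying one coordinate in \eqref{eq:trace} shows that $\bar\phi_\zeta$ factors through the norm on one coset of $\ker\eta$. It is non-zero on that coset, because some Hecke operator at an inert prime has non-zero eigenvalue. So $\bar\rho_i|_{G_E}$ is reducible, a contradiction.
\end{proof}

\subsection{Values at CM points}

Let $B=M_2(F)$, and take the embedding from $K\subset M_2(\Q)$ with fixed point $\tau$, where $\cO_K=\Z+\Z\tau$. Choose $\Omega_K$ so that $G(\tau)/\Omega_K^k$ is the value of a weight $k$ elliptic modular form $G$ on $\C/\cO_K$, for a differential which is a generator at $p$.

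Call a Hilbert modular form of level prime to $p$ \emph{integral} if its Fourier coefficients are integral. By the $q$-expansion principle \cite{Rap}, prime-to-$p$ translation preserves integrality and non-vanishing modulo $p$. Restricting to the diagonal shows that, in parallel weight $k$, the values of an integral form at our CM points are integral multiples of $\Omega_K^{kd}$.

We use Shimura's formula \cite{Shi} for the Petersson norm of the depletion $f_i^S$, at any level $K_0(\mathfrak n)$ that it has, with $\mathfrak n$ supported exactly on $S$:
\begin{equation}\label{eq:pet}
\langle f_i^S,f_i^S\rangle\sim D\cdot L^{*S}(\ad\rho_i).
\end{equation}
The measure is $dx\,dy/y^2$ at each real place, and we divide by the centre.

\begin{proposition}\label{prop:cmvalues}\leavevmode
\begin{enumerate}
\item[(i)] Let $\psi$ have the type $1$ infinity type which pairs with holomorphic forms. Suppose that the Euler factors of $L(\frac12,f_{2,E}\otimes\psi)$ at $S$ are units. Then $L^{*S}(f_2,\psi)\sim P_S(f_2,\psi)^2$.
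\item[(ii)] Let $\nu$ have type $n\in\{1,2\}$, be ramified at $\fl$, and be unramified outside $S$. Then $L^{*S}(\nu)/\Omega_K^{2nd}$ is integral.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Apply Waldspurger's formula to $(f_2)_\psi$ and to its translate by the element of $\GL_2(\Z)$ which conjugates $K$. The two periods are equal. At $v\in S$, the translation multiplies the local integral by $\gamma(\frac12,f_2\otimes\psi_v)$, which is a unit.

Normalise by $\langle f_2^S,f_2^S\rangle$. The local terms in \eqref{eq:wald} are then units, and the factor $\pi^d$ is absent. So
\[
P_S(f_2,\psi)^2\sim D^{-1}\langle f_2^S,f_2^S\rangle\,L^S(\tfrac12,f_{2,E}\otimes\psi)/L^S(1,\ad f_2).
\]
Now use \eqref{eq:pet}.

(ii) This is Katz's integrality \cite{Katz}, and we check the power of $D$. Take the Schwartz function on $\A_{E,f}$ equal to $\nu^{-1}$ on $\cO_{E,v}^\times$ for $v\in S$, and to $1_{\cO_{E,v}}$ elsewhere. Let $G$ be the associated weight $2$ Eisenstein series, which is $D^{3/2}\pi^{-2d}$ times a weighted sum of the terms $N(cz+c')^{-2}$.

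In the diagonal coordinates at $\fl$ it has no constant term. Its other coefficients are integral, and are indexed by $\beta\in F$ lying in the inverse different at $p$. For $n=1$, the $\nu$-weighted sum of its CM values is $\sim L^{*S}(\nu)$.

For $n=2$, the same is true of $D\cdot\partial G$, where $\partial$ is the product of the $d$ Maass--Shimura operators. On the diagonal, $D\partial$ multiplies the $\beta$-th term by $D\prod_\sigma(\sigma\beta-2Y)$, with $Y=1/4\pi y$. This polynomial in $Y$ is integral. So we obtain nearly holomorphic elliptic modular forms of weight $4d$ with integral expansions. Their values at $\tau$ are integral multiples of $\Omega_K^{4d}$, since the CM splitting of the Hodge filtration is integral at $p$.
\end{proof}

Let $C$ be the $p$-part of $\cT(F)\backslash\cT(\A_f)/\cT(\hat\cO_F)$, with universal character $\boldsymbol\chi$. Let $\breve\cO$ be the ring of integers of the completed maximal unramified extension of $\cO[1/p]$.

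\begin{proposition}\label{prop:cm}
There is a character $\psi_0$ of type $1$, unramified outside $\ell$, such that
\[
P_{S_0}(f_2,\psi_0\xi\boldsymbol\chi)/\Omega_K^{2d}\in\breve\cO[C]
\]
has non-zero reduction for infinitely many $\xi\in\hat\Gamma$.
\end{proposition}

\begin{proof}
Both cosets of $\ker\eta$ contain primes with non-zero residual Hecke eigenvalue. So $f_2^{S_0}$ is non-zero modulo $p$ on some connected component containing one of our CM points. Write it there as a classical form, with the CM point at $\tau$.

Let $G$ be the product of its distinct translates under $\SL_2(\cO_F\otimes\Z_\ell)$. Then $G$ is non-zero modulo $p$ and has level prime to $\ell$. For a suitable integer $t$ prime to $p$, translation by $t\cO_F[1/\ell]$ preserves the $\ell$-adic Hecke orbit of $\tau$.

For $b\in t\cO_F[1/\ell]$, the restriction of $G(z+b)$ to the diagonal is $\sum_\beta a(\beta)e^{2\pi i\Tr b\beta}q^{\Tr\beta}$. Each power of $q$ involves finitely many $\beta$, and these give distinct characters of $b$, with values in $\mu_{\ell^\infty}$. So the restriction is non-zero modulo $p$ for some $b$. It is then an elliptic modular form with finitely many zeros, while the points $\tau+t/\ell^n$ have infinitely many reductions. Thus $G$ is non-zero modulo $p$ at a point $y$ of the $\ell$-adic orbit.

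The $\fl$-adic Hecke orbit of $y$ in the ordinary locus is infinite, as the endomorphism rings show. Its Zariski closure is stable under finite \'etale correspondences which act transitively on the orbit. So no point of the orbit is isolated in the closure, and $G$ is non-zero at infinitely many of these points.

By the Iwasawa decomposition, such points have the form $t'n(\beta)$. Here $t'\in\cT(\A_f^p)$ and $\beta\in F\otimes\Q_\ell$, with $\beta_v$ fixed for $v\ne\fl$ and $\beta_\fl$ unbounded. The factor $f_2^{S_0}$ of $G$ is non-zero at them.

Expand the Kirillov function of $n(\beta)f_2^{S_0}$ in characters of $\prod_{v\mid\ell}\cO_v^\times$, a group of pro-order prime to $p$. Then expand in characters of the prime-to-$p$ part of the class group. We obtain characters with the required non-vanishing, of unbounded conductor at $\fl$ and bounded conductor elsewhere. They lie in finitely many cosets of $\hat\Gamma$.
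\end{proof}

\subsection{Choice of the characters}

\begin{theorem}\label{thm:choice}
For every $\epsilon>0$ there are $S,\psi_1,\psi_2$, satisfying the assumptions of \S\ref{sec:endo}, such that
\begin{align*}
\ord\Lambda^S&\le3\delta(\ad\rho_1)+\delta(\ad\rho_2)+8d\ord\Omega_K+\epsilon,\\
\textstyle\sum_j\delta^S(\nu_j)&\ge8d\ord\Omega_K-\epsilon .
\end{align*}
\end{theorem}

\begin{proof}
\emph{Step 1: the residual characters.} Take $\psi_2\in\hat\Gamma$ of large order. Then take $\psi=\psi_0\xi$ as in Proposition \ref{prop:cm}, with $\xi$ of much larger order. We will obtain $\psi_1$ by twisting $\psi$ by a character of $p$-power order, so the $\bar\nu_j$ are now fixed.

By Proposition \ref{prop:vatsal}, we may assume that the definite periods for $(f_1,\psi)$, $(f_1,\psi_2)$, $(f_2,\psi_2)$ and their duals are units. The characters $\bar\psi,\bar\nu_j$ have large order on each decomposition group above $p$ or $S_0$. So \S\ref{sec:selmer} applies to the $\nu_j$ over $E$, with square matrices, and the places above $S_0$ are inactive. The Euler factors in Proposition \ref{prop:cmvalues}(i) are units.

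Let $\sigma$ be an element of wild inertia above $\fl$ which generates $1+\ell\Z_\ell$. It acts on the six characters $\bar\nu_j^{\pm1}$ by distinct scalars different from $1$. As $\omega|_{G_E}\ne1$, Lemma \ref{lem:generic} applies to them.

Call a degree one prime of $E$ \emph{admissible} if it is not above $pS_0$ and has Frobenius $\sigma$ in $E_n=E(\bar\nu_1,\bar\nu_2,\bar\nu_3,\mu_{p^n})$. Such a prime and its conjugate are inactive for the $\nu_j$. The values of $\bar\psi$ and $\bar\psi_2$ there have large order. So the Euler factors of $f_i\otimes\psi$ and $f_i\otimes\psi_2$ there are units.

\emph{Step 2: lifting the class group.} Let $U$ be the finite group of $\alpha\in E^\times/E^{\times p}$ such that $(\alpha)$ is a $p$-th power. No non-trivial $\alpha$ becomes a $p$-th power in $E_n$, since $E_n/E$ is abelian and $\mu_p\not\subset E$. So there is a set $Q$ of at most $\dim U$ admissible primes such that $U$ injects into $\prod_{w\in Q}k(w)^\times/p$.

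Suppose that $\mathfrak a^{p^j}=(\alpha)$, with $j\le n$ and $\alpha\equiv1$ modulo $Q$. Then $\alpha$ is a $p$-th power. Its $p$-th root is a $p^{n-1}$-th power modulo $Q$, because $p^n\mid q_w-1$. Continuing, we find that $\mathfrak a$ is principal.

So the $p^n$-torsion of the ray class group modulo $Q$ dies in the class group. Hence, for large $n$, every homomorphism $C\to\Z/p^e$ lifts to a character $G_E\to\Z/p^n$ ramified only at $Q$. Taking minus parts, we may assume that the lifts are anticyclotomic. Choose such lifts for the coordinates of a decomposition of $C$ into cyclic groups.

\emph{Step 3: generic Selmer groups.} Adjoin the characters $\xi'-\xi'^c$, for $\xi'$ in a basis provided by Lemma \ref{lem:generic}. On $\bar\nu_j$, the map $\beta_{\xi'^c}$ is conjugate to $\beta_{\xi'}$ on $\bar\nu_j^{-1}$. So these differences span $\Hom(\tH^1,\tH^2)$ for each $\bar\nu_j$.

Altogether we have an anticyclotomic character $\boldsymbol\xi$ with values in $(\Z/p^n)^s$, where $s$ can be taken independent of $n$. Let $S$ consist of $S_0$ and the places below the primes used. Twist $\psi$ by $\boldsymbol\xi$, and consider the following elements of the group ring, lifted to $\breve\cO[[X_1,\dots,X_s]]$:
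\begin{itemize}
\item the three determinants of the Selmer complexes of the twisted $\nu_j$;
\item the period $P_S(f_2,\psi\boldsymbol\xi)/\Omega_K^{2d}$.
\end{itemize}
Their reductions have orders of vanishing bounded independently of $n$. For the determinants, this is because the linear part is a generic matrix. The period maps to a unit multiple of the element of Proposition \ref{prop:cm}, and the augmentation ideal of $\overline\F_p[C]$ is nilpotent. Let $b$ bound the order of the product of the four series.

\emph{Step 4: specialisation.} A non-zero series over $\F_p$ stays non-zero under some substitution $1+X_i=(1+X)^{a_i}$. By Chevalley's lemma, there is $\lambda$ such that every series of order at most $b$ has order at most $\lambda$ after some such substitution. This statement is unaffected by extension of scalars.

Make this substitution, and let $1+X$ be a primitive $p^n$-th root of unity. For large $n$, the product of the four series then has valuation at most $\lambda/\varphi(p^n)<\epsilon/4$. Let $\psi_1$ be the corresponding twist of $\psi$.

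The definite periods are still units, being congruent to the earlier ones times unit Euler factors. Proposition \ref{prop:definite} evaluates the four definite factors of $\Lambda^S$, and Proposition \ref{prop:cmvalues}(i) bounds the other two. This gives the first inequality. The characters $\nu_j$ have types $2,1,1$, so Proposition \ref{prop:cmvalues}(ii) gives the second.
\end{proof}

\section{Comparison of periods}\label{sec:periods}

It remains to bound $\delta(\ad\rho_1)$. Period relations of this kind were proved for real quadratic fields in \cite{TU}. For our field $F$, we need many twisted $L$-values of $f$ to be units simultaneously.

\subsection{Modular symbols}

The next lemma is close to the theorem of \cite{Cusp} on generation of homology by symbols with prime power denominators. We give a direct proof of the form that we need. Its notation is local to this subsection.

\begin{lemma}\label{lem:symbols}
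Let $3\nmid M$. Let $\Phi\ne0$ be an $\F$-valued modular symbol on $\Gamma_0(3^sM)$, with a character and a sign. Suppose that $\Phi$ is an eigensymbol with irreducible Galois representation, and is equal to its depletion at $3$. Then
\[
\sum_a\kappa(a)\Phi\{\infty,a/3^n\}\ne0
\]
for all but finitely many primitive characters $\kappa$ of $3$-power conductor $3^n$ whose parity is the sign of $\Phi$.
\end{lemma}

\begin{proof}
Enlarge $s$ and $\F$ so that $\mu_{3^\infty}(\F)=\mu_{3^s}$. Write $[r]=\Phi\{\infty,r\}$. For a primitive $3^s$-th root of unity $\zeta$, put $[r]_\zeta=\sum_{z\bmod3^s}\zeta^z[r+z/3^s]$. Since $\Phi$ is depleted, $3^s[r]=\sum_\zeta[r]_\zeta$.

Suppose that the sum vanishes for infinitely many $\kappa$. Taking traces as in \eqref{eq:trace}, we find one $\zeta$ and infinitely many $n$ such that
\begin{equation}\label{eq:bad}
[y/3^n]_{\zeta^{1/y}}=0\quad\text{for all }y\text{ prime to }3 .
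\end{equation}

\emph{Step 1: vanishing at many levels.} Let $e$ run over a set of representatives of $(\Z/3^s)^\times$ which are prime to $3$. Choose two large exponents $n$ and $n'=n+k$ satisfying \eqref{eq:bad}, with $k\ge s$ and $3^k\equiv1$ modulo every $Me$. Let $(n+s)/2\le m\le n-s$, and put $j=n-m$. For $x$ prime to $3$, set
\[
x'=x+3^je,\qquad w=(1-3^k)/e,\qquad u=xw+3^j .
\]
Let $\gamma\in\Gamma_0(3^sM)$ have first column $(u,3^mw)$. Then $\gamma^{-1}$ sends $x/3^m$ to $y/3^n$ and $x'/3^m$ to $y'/3^{n'}$, where $uy\equiv x\pmod{3^n}$ and $uy'\equiv x'\pmod{3^{n'}}$. Hence
\[
[x/3^m]-[x'/3^m]=c\bigl([y/3^n]-[y'/3^{n'}]\bigr),
\]
where $c$ depends only on $u$ modulo $3^sM$.

Modulo $3^s$ we have $y\equiv y'\equiv e$ and $u\equiv x/e$. Replacing $x$ by $x+3^{m-s}z$ leaves $c$ unchanged. It adds $z/(3^su^2)$ to both $y/3^n$ and $y'/3^{n'}$, modulo $\Z$. Put $\zeta'=\zeta^{e/x^2}$, multiply by $\zeta'^z$, and sum over $z$. The right side vanishes by \eqref{eq:bad}, so $[x/3^m]_{\zeta'}=[x'/3^m]_{\zeta'}$.

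Since $m-j\ge s$, we can iterate to see that $[x/3^m]_{\zeta'}$ is invariant under translation by $e/3^s$. This translation multiplies it by $\zeta'^{-e}\ne1$, so it is zero. As $e$ varies, $\zeta'$ runs over all primitive roots. Therefore $[x/3^m]=0$ for all $x$ prime to $3$. The set $\mathcal M$ of such $m\ge s$ thus contains arbitrarily long intervals.

\emph{Step 2: connectivity.} Fix $m_0\in\mathcal M$, and let $\gamma\in\Gamma_1(3^{m_0}M)$ have lower left entry exactly divisible by $3^{m_0}$. By Vaserstein's theorem \cite{Vas}, $\gamma$ is a product of upper unipotents over $\Z[1/3]$ and lower unipotents over $M\Z[1/3]$. So there is a chain $P_0,\dots,P_{2r}$ in $\Z[1/3]^2$, from $\infty$ to $\gamma\infty$, with these properties: consecutive vectors form a basis, and $M$ divides the second coordinate of each $P_{2i}$.

We modify $P_1,P_2,\dots,P_{2r-1}$ in turn. After scaling, $P_{i+1}=P_{i-1}+wP_i$. If $w=0$, shorten the chain. Otherwise replace $P_i$ by
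\[
P_i+w^{-1}(1-3^{-k})P_{i-1},
\]
where $k$ is a large multiple of the order of $3$ modulo $Mw$. The properties of the chain are preserved. The distance from $P_{i-1}$ to $P_i$ in $\mathbb P^1(\Q_3)$ becomes $3^{-m}$, with $m-k$ constant. So we can arrange that $m\in\mathcal M$ and $m>m_0$.

At the end, the last edge has distance $3^{-m_0}$, and each $P_{2i}$ lies in $\Gamma_0(3^sM)\infty$. Each edge is therefore equivalent to $\pm\{\infty,x/3^m\}$ with $m\in\mathcal M$. Hence $\Phi\{\infty,\gamma\infty\}=0$. These $\gamma$ generate $\Gamma_1(3^{m_0}M)$. So $\Phi$ is a boundary symbol, contradicting irreducibility.
\end{proof}

\subsection{The period inequality}

\begin{theorem}\label{thm:period}
We have $\delta(\ad\rho_1)\le d\ord\Omega_f$.
\end{theorem}

\begin{proof}
Let $\chi$ be a character of $F/\Q$, and $\kappa$ a Dirichlet character of large $3$-power conductor. We may absorb the $3$-part of $\chi$ into $\kappa$. Consider the value of the $p$-adic $L$-function of $f$ \cite{MTT} which interpolates $L(f\otimes\chi\kappa,3)/\Omega_f^\pm$.

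By ordinarity, the primitive symbols of $f$ reduce to non-zero weight two symbols $\Phi_0^\pm$ of level $N_\bff p$. Up to a unit, the reduction of our value is a sum as in Lemma \ref{lem:symbols}. The relevant $\Phi$ is the depletion at $3$ of
\[
\sum_{b\in(\Z/t)^\times}\chi'(b)\,\Phi_0^\pm|n(b/t).
\]
Here $t$ is $p$ times the prime-to-$3p$ conductor of $\chi$, and $\chi'$ is $\chi^{-1}$ times a power of $\omega$.

This symbol is non-zero. At $p$, the twisting operator is a non-zero element of $\F[\Z/p]$, so it divides the norm element. The latter does not kill $\Phi_0^\pm$, because $U_p$ does not. At the other primes, use Lemma \ref{lem:deplete}.

So for almost all $\kappa$, these $p$-adic $L$-values are units for every $\chi$ at once. Let $S$ be the set of places above $3N$. The Euler factors at $S$ are units once $\kappa$ has large order. Take the product over $\chi$, as in Proposition \ref{prop:reduction}. For an even $\kappa^+$ and an odd $\kappa^-$, of large and different conductors, we obtain
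\begin{equation}\label{eq:twists}
L^{*S}(f_1\otimes\kappa^+)\,L^{*S}(f_1\otimes\kappa^-)\sim(\Omega_f^+\Omega_f^-)^d\sim\Omega_f^d .
\end{equation}

Let $\mathfrak n$ be a sufficiently divisible ideal supported on $S$. Let $G_1$ be the weight one Hilbert Eisenstein series attached to $(\kappa^+,\kappa^-)$. Let $G_3$ be the weight three series of level $\mathfrak n$ and inverse character attached to the cusp $\infty$, with constant term $D^{5/2}\pi^{-3d}L^S(3,\kappa^+\kappa^-)$. Both are integral. For this constant term, use the functional equation and the integrality of generalised Bernoulli numbers.

Rankin--Selberg unfolding \cite{Shi} gives
\[
\langle G_1G_3,f_1^S\rangle\sim D^6\pi^{-6d}\prod_\pm L^S(\tfrac32,f_1\otimes\kappa^\pm)=D\prod_\pm L^{*S}(f_1\otimes\kappa^\pm).
\]
By \eqref{eq:twists}, this is $\sim D\Omega_f^d$. The functional $G\mapsto\langle G,f_1^S\rangle/\langle f_1^S,f_1^S\rangle$ computes the first Fourier coefficient of the $f_1$-isotypic part of $G$. This follows from the Kirillov inner product, since $f_1^S$ has Kirillov functions $1_{\cO_v^\times}$.

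Apply the argument of Proposition \ref{prop:cong} to the ordinary deformation ring of $\bar\rho_1$, with fixed determinant and no condition at $S$. It gives an integral Hecke operator which is a multiple of the $f_1$-projector, by a scalar of valuation $\ord\Sel^S(\ad\rho_1)$. Applying this operator to $G_1G_3$, and using \eqref{eq:pet}, we find
\[
\ord\Sel^S(\ad\rho_1)+d\ord\Omega_f-\ord L^{*S}(\ad\rho_1)\ge0 .
\]
Now use \eqref{eq:imprim}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Work in a local factor of $\cR$. Insert the characters of Theorem \ref{thm:choice} in Theorem \ref{thm:key}. The terms $\delta(\ad\rho_i)$ are finite by \eqref{eq:TW}. The contributions of $\rho_2$ and of $\Omega_K$ cancel, leaving
\[
\delta(M_0)\le2\delta(\ad\rho_1)+2\epsilon .
\]
Let $\epsilon\to0$ and apply Theorem \ref{thm:period}. We get $\delta(M_0)\le2d\ord\Omega_f$. By Proposition \ref{prop:reduction}, $h$ is a unit.
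\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For (i), we have $\ord\Sel(T_x)=\ord\cL^{\rm alg}(x)=\ord\cL(x)$, and \eqref{eq:interp} applies. For (ii), $h_0$ divides $h$, so it is a unit. Thus $z_x$ is a unit times the vector of maximal minors of a presentation $\cO^{r+1}\to\cO^r$ of $\tH^2(T_x,T_x^\flat)$. The claim follows from the Smith normal form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
In both cases, the $p$-stabilised forms lie in primitive Hida families of the same tame levels. Hypotheses (H1) and (H3) hold for large $p$. So does (H2), by Serre's open image theorems and, in (ii), the irreducibility of $\rho|_{G_{\Q^{\rm ab}}}$.

In (i) we have $m=1$. For large $p$, a failure of ordinarity or of (H4) means that $a_p(A)$ or $a_p(A')$ lies in $\{0,\pm1\}$, that $a_p(A)=a_p(A')$, or that $a_p(A)a_p(A')=1+bp$ with $|b|\le4$. Each of these conditions cuts out a proper closed subset of the connected monodromy group of $A\times A'$. So it holds for a set of primes of density zero.

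In (ii), $\rho$ is modular by the theorem of Khare and Wintenberger, and the assumption on $p$ is (H4). Apply Theorem \ref{thm:B}(i) with $(k,l,s)=(2,1,1)$, noting that $\pi^2\Omega_f\sim\Omega_A^+\Omega_A^-$.
\end{proof}

\begin{remark}
The proof shows that Theorem \ref{thm:period} is in fact an equality. So the adjoint Selmer group of the base change of $f$ to $F$ has the order predicted by the periods of $f$ over $\Q$.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AK} M. Agarwal, K. Klosin, \emph{Yoshida lifts and the Bloch--Kato conjecture for the convolution $L$-function}, J. Number Theory 133 (2013).
\bibitem{ANT} P. Allen, J. Newton, J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).
\bibitem{AL} A. Arlandini, D. Loeffler, \emph{On the factorisation of the $p$-adic Rankin--Selberg $L$-function in the supersingular case}, arXiv preprint (2021).
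\bibitem{BP} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020).
\bibitem{BPCZ} R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).
\bibitem{BDSP} S. B\"ocherer, N. Dummigan, R. Schulze-Pillot, \emph{Yoshida lifts and Selmer groups}, J. Math. Soc. Japan 64 (2012).
\bibitem{BCS} A. Burungale, F. Castella, C. Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, IMRN (2025).
\bibitem{BO} K. B\"uy\"ukboduk, T. Ochiai, \emph{Main conjectures for higher rank nearly ordinary families, I}, arXiv:1708.04494.
\bibitem{CW} F. Castella, X. Wan, \emph{The Iwasawa main conjectures for $\GL_2$ and derivatives of $p$-adic $L$-functions}, Adv. Math. 400 (2022).
\bibitem{CH} S.-Y. Chen, M.-L. Hsieh, \emph{On primitive $p$-adic Rankin--Selberg $L$-functions}, Adv. Stud. Pure Math. 86 (2020).
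\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{CV} C. Cornut, V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005).
\bibitem{Cusp} \emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, arXiv:2612.21606.
\bibitem{Das} S. Dasgupta, \emph{Factorization of $p$-adic Rankin $L$-series}, Invent. Math. 205 (2016).
\bibitem{Dia} F. Diamond, \emph{The Taylor--Wiles construction and multiplicity one}, Invent. Math. 128 (1997).
\bibitem{Ger} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).
\bibitem{Hida} H. Hida, \emph{A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms, II}, Ann. Inst. Fourier 38 (1988).
\bibitem{Hsieh} M.-L. Hsieh, \emph{Hida families and $p$-adic triple product $L$-functions}, Amer. J. Math. 143 (2021).
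\bibitem{HP} M.-L. Hsieh, B. Palvannan, \emph{On the congruence ideal associated to $p$-adic families of Yoshida lifts}, arXiv:2505.09975.
\bibitem{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem{Katz} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).
\bibitem{KLZ} G. Kings, D. Loeffler, S. L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).
\bibitem{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem{MTT} B. Mazur, J. Tate, J. Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{Rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compos. Math. 36 (1978).
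\bibitem{Shi} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).
\bibitem{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. 195 (2014).
\bibitem{Thorne} J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem{TU} J. Tilouine, E. Urban, \emph{Integral period relations and congruences}, Algebra Number Theory 16 (2022).
\bibitem{Vas} L. Vaserstein, \emph{On the group $\SL_2$ over Dedekind rings of arithmetic type}, Mat. Sb. 89 (1972); see also B. Liehl, J. reine angew. Math. 323 (1981).
\bibitem{Vat} V. Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. 116 (2003).
\bibitem{Wal} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. 54 (1985).
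\bibitem{Wan} X. Wan, \emph{Iwasawa main conjecture for Rankin--Selberg $p$-adic $L$-functions}, Algebra Number Theory 14 (2020).
\bibitem{Xu} R. Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.
\bibitem{Zhang} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014).
\end{thebibliography}

\end{document}
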